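\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[PL $8$-manifolds as orbifolds]{PL $8$-manifolds as orbifolds and as Gromov--Hausdorff limits}
\author{Claude}
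\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 57R18, 57R10, 57R60}
\keywords{orbifold, collapse, non-smoothable manifold, exotic sphere}

\begin{abstract}
We show that every homotopy $7$-sphere bounds a smooth orbifold homeomorphic to a disk. Consequently every closed piecewise linear $8$-manifold, smoothable or not, is homeomorphic to a smooth orbifold. It is also a collapsed limit of Riemannian manifolds with sectional curvature bounded below, and a non-collapsed limit of Riemannian manifolds with bounded Ricci curvature. Thus the Kirby--Siebenmann class is not the only obstruction to smoothing a topological manifold that arises as such a limit.
\end{abstract}

\maketitle

\section{Main results}

A family of Riemannian manifolds with a common curvature bound can be studied through its Gromov--Hausdorff limits. For this one needs to know which spaces occur as limits, and how much of the smooth structure they retain. The basic examples are orbit spaces. If a compact connected Lie group acts on a closed manifold, then the orbits can be shrunk while the sectional curvature stays bounded below \cite{Cheeger,Yamaguchi}. In particular every closed Riemannian orbifold is such a limit.

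If the dimension does not drop, a limit with a lower sectional curvature bound is homeomorphic to a smooth manifold, by Perelman's stability theorem \cite{Kapovitch}. If the dimension drops, the limit need not be a manifold, and even when it is a manifold it need not be smoothable. For $n\geqslant 5$ the quotient of $\R^n=\C^2\times\R^{n-4}$ by the binary icosahedral group $\Gamma\subset \mathrm{SU}(2)$ is homeomorphic to $\R^n$, by the double suspension theorem of Edwards and Cannon \cite{Edwards,Cannon}. This local model appears in Lange's classification of the orbifold singularities that are topological manifolds \cite{Lange}, and in the work of Galaz-Garc\'ia and Zarei on topological manifolds of cohomogeneity one \cite{GGZ}. Ge and Qian \cite{GeQian} recently used it to construct collapsed limits that are topological manifolds with non-zero Kirby--Siebenmann class.

The examples in \cite{GeQian} are not smoothable because they have no piecewise linear (PL) structure. They leave untouched the classical obstructions to smoothing, which come from exotic spheres and first appear in dimension $8$.

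\begin{question}
Suppose that a limit of closed Riemannian manifolds with sectional curvature bounded below, or the underlying space of an orbifold, is homeomorphic to a closed PL manifold. Is it smoothable?
\end{question}

To our knowledge this has been open in both cases. The answer is negative, and in dimension $8$ there is no restriction at all.

\begin{theorem}\label{T: orbifold}
Every closed PL $8$-manifold is homeomorphic to the underlying space of a closed smooth orbifold whose non-trivial local groups are isomorphic to $\Gamma$ or $\Gamma\times\Gamma$.
\end{theorem}

The dimension $8$ is the first in which this has content, since PL manifolds of lower dimension are smoothable. The orbifolds we construct can be approximated by smooth manifolds in two ways.

\begin{theorem}\label{T: limits}
Every closed connected PL $8$-manifold $X$ carries a length metric $d$, inducing its topology, with the following properties.
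\begin{enumerate}[(i)]
\item There are Riemannian metrics with $\sec\geqslant -1$ on a fixed closed smooth manifold which collapse to $(X,d)$. In particular $(X,d)$ is an Alexandrov space.
\item There are Riemannian metrics on a fixed closed smooth $8$-manifold, with $|\Ric|\leqslant 1$ and volume bounded away from zero, which converge to $(X,d)$.
\end{enumerate}
\end{theorem}

Both theorems apply to \emph{Milnor's manifold}, obtained by coning off the boundary of the $8$-dimensional $E_8$-plumbing. It is $3$-connected, and it is not homotopy equivalent to any closed smooth manifold (see Remark~\ref{R: Milnor}). Taking products gives examples in all higher dimensions.

\begin{corollary}\label{C: all dimensions}
For every $n\geqslant 8$ there is a closed PL $n$-manifold, simply-connected if $n\neq 9$, which is not homeomorphic to a smooth manifold, but which underlies a smooth orbifold and is a limit in both senses of Theorem~\ref{T: limits}, with $n$ in place of $8$.
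\end{corollary}

An Alexandrov metric on $X$ could also be obtained by coning off exotic spheres of positive sectional curvature, such as the one proposed by Petersen and Wilhelm \cite{PW}. Such cones are not orbifolds, and this would not provide approximating manifolds. We use no curvature property of exotic spheres. Instead we fill them in the following way.

\begin{theorem}\label{T: disks}
Every smooth homotopy $7$-sphere is the boundary of a compact smooth orbifold whose underlying space is homeomorphic to $\D^8$. The singular set lies in the interior, and the non-trivial local groups are isomorphic to $\Gamma$ or $\Gamma\times\Gamma$.
\end{theorem}

To prove Theorem~\ref{T: disks} we start from a bundle with fiber $\C^2/\Gamma$ over a $4$-orbifold whose singular points are themselves modeled on $\C^2/\Gamma$. The singular points of the base come from $E_8$-plumbings capped by cones, a building block also used in \cite{GeQian}. Near such a point base and fiber can be interchanged, so the bundle can be plumbed with itself. We choose the data so that the self-intersection number and the first Pontryagin class both vanish on the core of the plumbing. Smooth handles then make the orbifold contractible. Finally we resolve the singularities and compute that the boundary has Eells--Kuiper invariant $5/28$, so that it generates the group of homotopy $7$-spheres.

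We do not know what happens for the obstructions in the next dimensions.

\begin{question}
Does the exotic $8$-sphere bound an orbifold homeomorphic to $\D^9$? Does Kervaire's $10$-manifold underlie an orbifold?
\end{question}

In Section~\ref{S: Preliminaries} we collect the facts we need about the cone $\C^2/\Gamma$, its resolution, and homotopy spheres. In Section~\ref{S: plumbing} we construct the plumbing and compute the invariants of its resolution. Theorems~\ref{T: disks} and~\ref{T: orbifold} are proved in Section~\ref{S: disks}. Theorem~\ref{T: limits} and Corollary~\ref{C: all dimensions} are proved in Section~\ref{S: metrics}.

\section{Preliminaries}\label{S: Preliminaries}

Orbifolds are smooth and effective. Their boundaries are smooth manifolds disjoint from the singular set. Homology and homotopy groups of an orbifold always mean those of its underlying space, and homology has integer coefficients unless stated otherwise. A bar denotes reversal of orientation.

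\subsection{The icosahedral cone}

Let $C$ be the quotient by $\Gamma$ of the closed unit ball in $\C^2$, with its complex orientation. Its boundary $P=\Sp^3/\Gamma$ is the Poincar\'e homology sphere. Since $-1\in\Gamma$, the circle $\T$ of unit complex numbers acts on $\C^2/\Gamma$ by
\[
\lambda\cdot[v]=[\lambda^{1/2}v].
\]
Square roots exist locally, so a bundle with fiber $C$ and structure group $\T$ over a smooth manifold is an orbifold.

\begin{lem}\label{L: manifold}
An $8$-orbifold whose singularities are locally modeled on $\R^4\times \C^2/\Gamma$ or on $\C^2/\Gamma\times\C^2/\Gamma$ has a topological manifold as underlying space.
\end{lem}

\begin{proof}
This is a special case of \cite{Lange}, and we recall the argument. By the double suspension theorem \cite{Edwards,Cannon}, the space $\R^k\times\C^2/\Gamma$ is a manifold for $k\geqslant 1$. The second model is the open cone over the join $P\ast P$. This join is locally homeomorphic to $\R^3\times\C^2/\Gamma$, so it is a closed manifold. It is simply-connected and has the homology of $\Sp^7$. Hence it is homeomorphic to $\Sp^7$ by \cite{Newman}, and its open cone is homeomorphic to $\R^8$.
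\end{proof}

\subsection{The minimal resolution}\label{SS: resolution}

Let $R$ be the preimage of $C$ in the minimal resolution of $\C^2/\Gamma$, and let $\pi\colon R\to C$ be the resolution map. We use the following classical facts (see \cite{Durfee}). The $4$-manifold $R$ deformation retracts onto the exceptional set. This set consists of eight rational curves of self-intersection $-2$, meeting according to the $E_8$ diagram. Thus $R$ is simply-connected, its only non-zero reduced homology group is $\Lambda=H_2(R)$, and $\Lambda$ is unimodular and negative definite of rank $8$. The form $dz_1\wedge dz_2$ extends to a nowhere vanishing holomorphic $2$-form on $R$. In particular $R$ is spin.

The action of $\T$ lifts to $R$ and preserves each exceptional curve. It multiplies $dz_1\wedge dz_2$ by $\lambda$. Hence $\det_\C TR$ is equivariantly isomorphic to $R\times\C$, with the action of weight one on $\C$. Denote by $a_0$ the curve at the trivalent vertex of the diagram. It contains three fixed points, so $\T$ fixes it pointwise. Therefore at a point $x\in a_0$ the weights of $\T$ on $T_xR$ are $0$ along $a_0$ and $1$ normal to $a_0$.

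We need two elements $v,w\in\Lambda$. We list their coefficients in the basis of exceptional curves, first at $a_0$ and then outwards along the three arms:
\begin{align*}
v&=(30;\ 15;\ 20,10;\ 24,18,12,6),\\
w&=(135;\ 68;\ 91,46;\ 110,84,57,29).
\end{align*}
The coefficients of $v$ add up to $135$, and those of $w$ add up to $620$. For every exceptional curve $a$ one checks directly that
\begin{equation}\label{E: v and w}
v\cdot a=-\delta_{a,a_0},\qquad w\cdot a=-1.
\end{equation}
In particular $w\cdot w=-620$.

\subsection{Homotopy spheres}

Let $\Theta_7\cong\Z/28$ be the group of oriented diffeomorphism classes of homotopy $7$-spheres \cite{KM}. If $W$ is a compact oriented $8$-manifold bounded by a homotopy sphere, then $H^4(W,\partial W)\cong H^4(W)$. Hence the number $p_1^2[W]$ is defined.

\begin{thm}[Eells--Kuiper \cite{EK}]\label{T: EK}
Let $W$ be a compact smooth spin $8$-manifold whose boundary is a homotopy sphere $\Sigma$. Then
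\[
\mu(\Sigma)=\frac{p_1^2[W]-4\sign(W)}{896}\in\Q/\Z
\]
depends only on $\Sigma$, and $\mu$ is an isomorphism from $\Theta_7$ onto $\frac1{28}\Z/\Z$.
\end{thm}

The next lemma is well known. We include the proof for completeness.

\begin{lem}\label{L: 7-manifold}
Let $Y$ be a closed smooth $2$-connected $7$-manifold with $H_3(Y)\cong\Z$ and $p_1(Y)=0$. Then $Y$ is diffeomorphic to $(\Sp^3\times\Sp^4)\#\Sigma$ for a homotopy sphere $\Sigma$.
\end{lem}

\begin{proof}
Represent a generator of $H_3(Y)$ by an embedded sphere. Its normal bundle is trivial, since $\pi_2(\mathrm{SO}(4))=0$. The generator has intersection number $1$ with a class in $H_4(Y)$, so surgery on it yields a homotopy sphere $\Sigma$ (see \cite[Section~5]{KM}). Conversely, $Y$ is obtained by surgery on a $3$-sphere in $\Sigma$. Homotopic embeddings of $\Sp^3$ in a simply-connected $7$-manifold are isotopic \cite{Haefliger}, so this sphere is unknotted in a disk. Thus $Y$ is the connected sum of $\Sigma$ and the sphere bundle of a rank $4$ bundle $\xi$ over $\Sp^4$. From $H_3(Y)\cong\Z$ we get $e(\xi)=0$. Then $H^4(\Sp^4)$ injects into $H^4(Y)$, and so $p_1(\xi)=0$. These two classes determine $\xi$, which is therefore trivial.
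\end{proof}

\section{A plumbing of cone bundles}\label{S: plumbing}

\subsection{The base}

Let $DR=R\cup_P\overline R$ be the double of $R$. It is simply-connected and spin, and has signature $0$. Consider the closed simply-connected $4$-manifold
\[
\wt S=90\,DR\ \#\ 606\,\CP^2\ \#\ 67\,\overline{\CP}{}^2,
\]
where the connected sums are taken away from the $90$ copies of $\overline R$. We call these copies the \emph{caps}. Let $S_0$ be the complement of their interiors, and let $S$ be the orbifold obtained from $\wt S$ by replacing each cap $\overline R$ by $\overline C$.

Set $H=H_2(S_0)$. Since $P$ is a homology sphere, $H$ is a unimodular lattice, and $H_2(\wt S)$ is the orthogonal sum of $H$ and the homology groups of the caps. We have
\begin{equation}\label{E: signatures}
\sign(\wt S)=539,\qquad \sign(H)=539-90\cdot 8=-181.
\end{equation}
The space $S$ is simply-connected, with $H_2(S)\cong H$, $H_3(S)=0$ and $H_4(S)\cong\Z$.

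Let $t\in H^2(\wt S)$ be zero on each summand $DR$, a generator on each $\CP^2$, and three times a generator on each $\overline{\CP}{}^2$. Then
\begin{equation}\label{E: t}
t\equiv w_2(\wt S) \pmod 2,\qquad t^2[\wt S]=606-9\cdot 67=3.
\end{equation}
The Poincar\'e dual $\tau$ of $t$ lies in $H$. Let $L$ be a Hermitian line bundle over $\wt S$ with $c_1(L)=t$, and fix a trivialization of $L$ near each cap. By means of these trivializations we also regard $L$ as a bundle over $S$.

\subsection{The plumbing and its resolution}

Let $E\to S$ be the bundle with fiber $C$ associated to $L$, and let $\wt E\to\wt S$ be the associated bundle with fiber $R$. Over a cap these are the products $\overline C\times C$ and $\overline R\times R$, which we call \emph{blocks}.

Arrange the $90$ caps in $45$ pairs. For each pair, identify the two blocks by the orientation preserving map $(x,y)\mapsto(y,x)$. Then round the corners along $P\times P$, as in an ordinary plumbing. From $E$ we obtain a compact oriented orbifold $N$, and from $\wt E$ a compact oriented smooth manifold $\wt N$. The resolution maps fit together to a map $\pi\colon\wt N\to N$, which is a diffeomorphism over the regular part. In particular $\partial\wt N=\partial N$.

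\begin{lem}\label{L: N}
The following hold.
\begin{enumerate}[(i)]
\item The underlying space of $N$ is a topological manifold with boundary. It is homotopy equivalent to the wedge of $S$ and $45$ circles.
\item The boundary $\partial N$ is connected, and $\pi_1(\partial N)\to\pi_1(N)$ is surjective.
\item The manifold $\wt N$ is spin.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim of (i) is Lemma~\ref{L: manifold}. The bundle $E$ deformation retracts onto $S$, and its blocks are contractible. Hence, up to homotopy, identifying two blocks amounts to attaching an arc. This proves (i).

The boundary $\partial N$ is obtained from the $P$-bundle over $S_0$, which is connected, by gluing its boundary components $P\times P$ in pairs. A loop in $\partial N$ that crosses one of the $45$ seams once, and no other seam, represents the corresponding free generator of $\pi_1(N)$. This proves (ii).

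By Subsection~\ref{SS: resolution}, the vertical tangent bundle of $\wt E$ is a complex bundle whose first Chern class is the pull-back of $t$. So $w_2(\wt E)=0$ by \eqref{E: t}. The blocks are simply-connected, and thus have unique spin structures. Therefore the identifications lift to the spin structure of $\wt E$, which proves (iii).
\end{proof}

\subsection{The intersection form}

We describe three kinds of $4$-cycles in $\wt N$. Let $a$ and $b$ denote exceptional curves of $R$.

First, let $F$ be a closed oriented surface in the interior of $S_0$, representing a class $\alpha\in H$. Since $a$ is $\T$-invariant, it determines a subbundle of $\wt E|_F$ with fiber $a$. We denote the class of its total space by $\alpha\otimes a$. Second, each of the $45$ blocks of $\wt N$ contains the products $a\times b$. Third, choose a point $x\in a_0$ that lies on no other exceptional curve. It is fixed by $\T$, so it determines a section of $\wt E$. We denote by $z$ the image of $[\wt S]$ under this section.

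\begin{lem}\label{L: form}
We have $H_4(\wt N)=\Z z\oplus K$, where
\[
K=(H\otimes\Lambda)\oplus(\Lambda\otimes\Lambda)^{45}.
\]
The summands of $K$ are mutually orthogonal. The intersection form is the tensor product form on $H\otimes\Lambda$, and minus the tensor product form on each $\Lambda\otimes\Lambda$. Moreover,
\[
z\cdot z=-90,\qquad z\cdot(\alpha\otimes a)=\delta_{a,a_0}\,t(\alpha),\qquad z\cdot(a\times b)=0.
\]
\end{lem}

\begin{proof}
The base and the fiber of $\wt E$ have free homology concentrated in even degrees. Hence the Serre spectral sequence collapses, and
\[
H_4(\wt E)=\Z z\oplus\big(H_2(\wt S)\otimes\Lambda\big)=\Z z\oplus (H\otimes\Lambda)\oplus(\Lambda\otimes\Lambda)^{90}.
\]
The last $90$ summands are the fourth homology groups of the blocks. Since $H_3(R\times R)=0$, the Mayer--Vietoris sequence shows that $H_4(\wt N)$ is obtained by identifying these summands in pairs.

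The cycles generating different summands of $K$ are disjoint. If two surfaces in $S_0$ are transverse, then the subbundles over them meet only in the fibers over their intersection points. This gives
\[
(\alpha\otimes a)\cdot(\beta\otimes b)=(\alpha\cdot\beta)(a\cdot b).
\]
The sign on $\Lambda\otimes\Lambda$ occurs because a block is oriented as $\overline R\times R$.

The section $z$ is disjoint from the cycle $\alpha\otimes a$ if $a\neq a_0$. Its normal bundle in $\wt E$ is $\C\oplus L$, with the trivial summand tangent to $a_0$. Push it off along a section of $L$ whose restriction to $F$ is transverse to zero. It then meets $F\times a_0$ transversely, exactly over the zeros on $F$ and with their signs. Hence $z\cdot(\alpha\otimes a_0)=t(\alpha)$.

In each block of $\wt N$ the cycle $z$ consists of the two sheets $R\times\{x\}$ and $\{x\}\times R$, both oriented as $\overline R$. As relative cycles of the block they can be moved off $a\times b$, by moving $x$ off the exceptional set. So $z\cdot(a\times b)=0$.

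Finally, a second point $x'\in a_0$ gives a section of $\wt E$ that is homologous to the first one and disjoint from it. In $\wt N$ the two sections meet transversely, at the points $(x,x')$ and $(x',x)$ of each block. Both sheets and the block carry the opposite of the complex orientation, so each point has sign $-1$. Hence $z\cdot z=-90$.
\end{proof}

In particular $K$ is unimodular, and by \eqref{E: signatures} its signature is
\begin{equation}\label{E: sign K}
\sign(K)=(-181)(-8)-45\cdot 64=-1432.
\end{equation}

\subsection{The first Pontryagin class}

Write $p_1=p_1(\wt N)$.

\begin{lem}\label{L: p1}
We have
\[
p_1(z)=1620,\qquad p_1(\alpha\otimes a)=-4\,t(\alpha),\qquad p_1(a\times b)=0.
\]
\end{lem}

\begin{proof}
Along the section, the tangent bundle is $T\wt S\oplus\C\oplus L$. By the signature theorem, $p_1(z)=3\cdot 539+3=1620$. The class $p_1$ vanishes on a block because $H^4(R)=0$.

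Let $V\to F$ be the subbundle with fiber $a$. Let $u\in H^2(V)$ be the first Chern class of its tangent bundle along the fibers. The vertical tangent bundle of $\wt E$ restricts on $V$ to a sum of two line bundles, with first Chern classes $u$ and $t-u$. Classes of degree $4$ pulled back from $\wt S$ vanish on $V$. Hence
\[
p_1|_V=u^2+(t-u)^2=2u^2-2tu.
\]
The manifold $V$ is a linear $2$-sphere bundle over a surface. It bounds the associated disk bundle, so $u^2[V]=p_1(V)[V]=0$. Since $u$ has degree $2$ on the fibers, $tu[V]=2t(\alpha)$. The formula follows.
\end{proof}

The numerical data were chosen so that the following holds.

\begin{prop}\label{P: radical}
The class $s=z+\tau\otimes v$ generates the radical of the intersection form of $\wt N$, and $H_4(\wt N)=\Z s\oplus K$. Furthermore $p_1(s)=0$, and $\pi_\ast s$ generates $H_4(N)$.
\end{prop}

\begin{proof}
The decomposition holds because $\tau\otimes v\in K$. By Lemma~\ref{L: form} and \eqref{E: v and w},
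\[
s\cdot(\alpha\otimes a)=\delta_{a,a_0}t(\alpha)+t(\alpha)(v\cdot a)=0,
\]
and $s\cdot(a\times b)=0$. The coefficient of $a_0$ in $v$ is $30$, and $t(\tau)=3$. So
\[
s\cdot z=-90+30\cdot 3=0.
\]
Thus $s$ lies in the radical, and it generates the radical because $K$ is unimodular. The coefficients of $v$ add up to $135$, so Lemma~\ref{L: p1} gives
\[
p_1(s)=1620-4\cdot 3\cdot 135=0.
\]
Last, $\pi$ maps each cycle $\alpha\otimes a$ onto a surface, and it maps $z$ to the fundamental class of the zero section $S$. By Lemma~\ref{L: N} this class generates $H_4(N)$.
\end{proof}

\begin{remark}
With $m$ pairs of caps and any choice of the numbers of projective summands, the same computation gives
\[
s\cdot s=30\,t^2[\wt S]-2m,\qquad p_1(s)=3\sign(\wt S)-539\,t^2[\wt S].
\]
Our data give the smallest non-zero solution of $s\cdot s=p_1(s)=0$. There is no such solution with $m=0$, which is why the local group $\Gamma\times\Gamma$ appears.
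\end{remark}

\section{Orbifold disks bounded by exotic spheres}\label{S: disks}

\subsection{Attaching handles}

Since $N$ and $\wt N$ have the same smooth boundary, a handle attached to one of them can also be attached to the other.

\begin{prop}\label{P: contractible}
One can attach handles of indices $2$, $3$ and $5$ to $N$ so that the resulting orbifold $\Delta$ is contractible and has a homotopy sphere $\Sigma$ as boundary. The same handles attached to $\wt N$ give a smooth spin manifold $\wt\Delta$ with boundary $\Sigma$, and the inclusion induces an isomorphism $K\to H_4(\wt\Delta)$.
\end{prop}

\begin{proof}
All orbifolds in this proof are oriented topological manifolds with boundary, so Lefschetz duality applies to them.

Choose disjoint embedded circles in $\partial N$ representing generators of $\pi_1(\partial N)$. Attach $2$-handles along them, with framings for which the spin structure of $\wt N$ extends. Call the results $N_1$ and $\wt N_1$. Then $\partial N_1$ is simply-connected, and by Lemma~\ref{L: N}(ii) so is $N_1$. The group $H_2(N_1)$ is an extension of a subgroup of the free abelian group $H_2(N_1,N)$ by $H_2(N)\cong H$, and hence it is free. In degrees at least $3$ the homology has not changed, so it is $\Z$ in degree $4$ and zero otherwise.

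By duality $H_i(N_1,\partial N_1)\cong H^{8-i}(N_1)=0$ for $i\leqslant 3$. Thus
\[
\pi_2(\partial N_1)\cong H_2(\partial N_1)\cong H_2(N_1).
\]
Represent a basis of this group by disjoint embedded $2$-spheres in $\partial N_1$. Their normal bundles are trivial because $\partial N_1$ is spin. Attach $3$-handles along them, and call the results $N_2$ and $\wt N_2$. Then $N_2$ is simply-connected and has the homology of $\Sp^4$. Its boundary $Y$ is simply-connected. The inclusions induce isomorphisms $H_4(N)\cong H_4(N_2)$ and $H_4(\wt N)\cong H_4(\wt N_2)$, so Proposition~\ref{P: radical} also holds for $\wt N_2$.

Since $s$ lies in the radical, a non-zero multiple of $s$ comes from $H_4(Y)$. Applying $\pi_\ast$, we see that $H_4(Y)\to H_4(N_2)$ is non-zero. Therefore the map
\[
\Z\cong H_4(N_2)\to H_4(N_2,Y)\cong\Z
\]
vanishes. The exact sequence of the pair now shows that $Y$ is $2$-connected, that $H_3(Y)\cong\Z$, and that $H_4(Y)\to H_4(N_2)$ is an isomorphism. The image in $H_4(\wt N_2)$ of a generator of $H_4(Y)$ lies in the radical and is sent by $\pi_\ast$ to a generator. Hence this image is $\pm s$. As $p_1(s)=0$ and $H^4(Y)\cong\Z$, we conclude that $p_1(Y)=0$.

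By Lemma~\ref{L: 7-manifold} we have $Y=(\Sp^3\times\Sp^4)\#\Sigma$. Attach a $5$-handle along a product neighborhood $\D^3\times\Sp^4$ in the first summand, and call the results $\Delta$ and $\wt\Delta$. Their boundary is $\Sigma$. The orbifold $\Delta$ is simply-connected and acyclic, hence contractible. Furthermore
\[
H_4(\wt\Delta)=H_4(\wt N_2)/\Z s\cong K.
\]
Spin structures extend over handles of index at least $3$, so $\wt\Delta$ is spin.
\end{proof}

\subsection{Smooth structure of the boundary}

\begin{prop}\label{P: generator}
The homotopy sphere $\Sigma=\partial\Delta$ generates $\Theta_7$.
\end{prop}

\begin{proof}
We apply Theorem~\ref{T: EK} to $\wt\Delta$. Its intersection form is $K$, which has signature $-1432$ by \eqref{E: sign K}. By Lemma~\ref{L: form} and \eqref{E: v and w},
\[
(4\tau\otimes w)\cdot(\alpha\otimes a)=-4\,t(\alpha),\qquad (4\tau\otimes w)\cdot(a\times b)=0.
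\]
Comparing with Lemma~\ref{L: p1}, we see that $4\tau\otimes w$ is Poincar\'e dual to $p_1(\wt\Delta)$. Thus
\[
p_1^2[\wt\Delta]=16\,(\tau\cdot\tau)(w\cdot w)=16\cdot 3\cdot(-620)=-29760.
\]
It follows that
\[
\mu(\Sigma)=\frac{-29760+4\cdot 1432}{896}=-\frac{751}{28}\equiv\frac{5}{28}\pmod 1.
\]
Since $5$ is prime to $28$, the sphere $\Sigma$ is a generator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: disks}]
The underlying space of $\Delta$ is a compact contractible topological manifold whose boundary is homeomorphic to $\Sp^7$. Attaching a cone to the boundary gives a closed manifold homotopy equivalent to $\Sp^8$, and hence homeomorphic to $\Sp^8$ by \cite{Newman}. The boundary of $\Delta$ is bicollared in it. So $\Delta$ is homeomorphic to $\D^8$ by the generalized Schoenflies theorem \cite{Brown}. By Proposition~\ref{P: generator}, every homotopy $7$-sphere is a connected sum of copies of $\Sigma$. It bounds the boundary connected sum of as many copies of $\Delta$, which is again a topological disk.
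\end{proof}

\subsection{Orbifold structures on PL manifolds}

\begin{proof}[Proof of Theorem~\ref{T: orbifold}]
We may assume that the PL manifold $X$ is connected. Let $X_0$ be the complement of the interior of a PL disk. It is homotopy equivalent to a complex of dimension at most $7$. The obstructions to smoothing $X_0$ lie in the groups $H^{i+1}(X_0;\pi_i(\mathrm{PL}/\mathrm{O}))$, by \cite{HM}. Since $\mathrm{PL}/\mathrm{O}$ is $6$-connected \cite{HM,KM,Cerf}, these groups vanish. So $X_0$ has a smooth structure, and its boundary is a homotopy $7$-sphere.

Glue to $X_0$, by a diffeomorphism of the boundaries, the orbifold given by Theorem~\ref{T: disks}. The result is a closed orbifold $\mathcal X$ with the required local groups. Every homeomorphism of $\Sp^7$ extends radially over $\D^8$. Hence the underlying space of $\mathcal X$ is homeomorphic to $X$.
\end{proof}

\begin{remark}
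This homeomorphism is not PL for a triangulation of $\mathcal X$ adapted to the singular set. In such a triangulation some $4$-simplices have the Poincar\'e sphere as their link.
\end{remark}

\section{Approximating metrics}\label{S: metrics}

Let $\mathcal X$ be the orbifold constructed in the proof of Theorem~\ref{T: orbifold}. Its singular set lies in finitely many disjoint copies of $N$. Replacing each of them by $\wt N$ we obtain a closed smooth $8$-manifold $\wt{\mathcal X}$ and a map $\pi\colon\wt{\mathcal X}\to\mathcal X$. Recall that the \emph{distortion} of a map $f$ between metric spaces is the supremum of $|d(f(x),f(y))-d(x,y)|$.

\subsection{Metrics on the resolution}

Let $h_0$ be the flat metric on $\C^2/\Gamma$, and let $r$ be the distance to the vertex.

\begin{lem}\label{L: ALE}
For small $\varepsilon>0$ there are $\T$-invariant metrics $h_\varepsilon$ on $R$, equal to $h_0$ for $r\geqslant 3/4$, with the following properties. Their Ricci curvatures, and the lengths of the Killing field generating $\T$, are bounded independently of $\varepsilon$. The distortion of $\pi\colon(R,h_\varepsilon)\to(C,h_0)$ tends to zero with $\varepsilon$.
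\end{lem}

\begin{proof}
The minimal resolution of $\C^2/\Gamma$ carries a Ricci-flat K\"ahler metric $h$ with $\nabla^k(h-h_0)=O(r^{-4-k})$ for all $k\geqslant 0$, and $h$ is the only such metric in its K\"ahler class (see \cite{Kronheimer} and \cite[Theorem~8.2.3]{Joyce}). By uniqueness $h$ is $\T$-invariant. The Killing field has length $O(1+r)$.

The dilation by $1/\varepsilon$ lifts to an automorphism $\delta_\varepsilon$ of the resolution, which commutes with $\T$. The metric $\varepsilon^2\delta_\varepsilon^\ast h$ is Ricci-flat, and for it the Killing field has length $O(\varepsilon+r)$. On the annulus $1/2\leqslant r\leqslant 3/4$ it differs from $h_0$ by $O(\varepsilon^4)$ in the $C^2$-norm. Define $h_\varepsilon$ by interpolating between the two metrics on this annulus with a fixed radial cut-off function. This gives the stated bounds. The set $r\leqslant\sqrt\varepsilon$ has diameter $O(\sqrt\varepsilon)$, and outside it we have $|h_\varepsilon-h_0|_{h_0}=O(\varepsilon^2)$. Hence the distortion tends to zero.
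\end{proof}

Fix a metric on $S_0$ that continues the flat cone metric of the caps near $\partial S_0$. Fix also a unitary connection on $L$ that is trivial near the caps. Over $S_0$ we give $\wt E$ the connection metric, whose fibers are totally geodesic and isometric to $(R,h_\varepsilon)$ (see \cite[Theorem~9.59]{Besse}). We give each block the product metric $h_\varepsilon\oplus h_\varepsilon$, which is invariant under interchanging the factors. These metrics fit together to a smooth metric on $\wt N$. Near the boundary it does not depend on $\varepsilon$, so we can extend it by a fixed metric on the rest of $\wt{\mathcal X}$. Call the result $g_\varepsilon$. The same construction with $(C,h_0)$ in place of $(R,h_\varepsilon)$ gives an orbifold metric $g_0$ on $\mathcal X$.

\begin{prop}\label{P: Ricci}
The metrics $g_\varepsilon$ have uniformly bounded Ricci curvature, and their volumes are bounded away from zero. As $\varepsilon\to 0$ they converge to $(\mathcal X,g_0)$ in the Gromov--Hausdorff sense.
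\end{prop}

\begin{proof}
On the blocks the Ricci bound follows from Lemma~\ref{L: ALE}. Over $S_0$, let $\Omega$ be the curvature form of $L$ and let $\zeta$ be the Killing field of the fiber. On horizontal vectors, O'Neill's tensor is $-\frac12\Omega\otimes\zeta$. By the formulas for Riemannian submersions with totally geodesic fibers \cite[Proposition~9.36]{Besse}, the Ricci tensor differs from the sum of those of the base and the fiber by a term of size $O(|\Omega|^2|\zeta|^2+|\nabla\Omega||\zeta|)$. This is bounded by Lemma~\ref{L: ALE}. On the rest of $\wt{\mathcal X}$ the metric is fixed, which also bounds the volume from below.

The pull-back of a connection metric to a curve in the base is a Riemannian product. Hence, for such a metric, the distance between points $y$ and $y'$ is the infimum of
\[
\big(\operatorname{length}(\gamma)^2+d(\operatorname{hol}_\gamma y,y')^2\big)^{1/2}
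\]
over the curves $\gamma$ joining their base points, where $d$ is the distance in the fiber. Since $\pi\colon R\to C$ is equivariant, the distortion of the induced bundle map is at most that of $\pi\colon R\to C$.

Now cover $\mathcal X$ by finitely many open sets of three kinds: the interiors of the blocks; the interiors of the bundles over $S_0$ enlarged by the collars $r>3/4$ of the caps; and the components of the region where the metric does not depend on $\varepsilon$. Over each of them the distortion of $\pi$ for the intrinsic distances tends to zero. Choose $\ell>0$ small compared with a Lebesgue number of this cover. A minimizing curve in $\mathcal X$ can be cut into a bounded number of arcs of length at most $\ell$. This shows that distances in $\wt{\mathcal X}$ exceed those of the images by at most $o(1)$, uniformly. In particular the diameters are bounded, and the same subdivision of minimizing curves in $\wt{\mathcal X}$ gives the opposite inequality. So the surjective map $\pi\colon(\wt{\mathcal X},g_\varepsilon)\to(\mathcal X,g_0)$ has distortion tending to zero.
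\end{proof}

\subsection{Collapse of the frame bundle}

\begin{proof}[Proof of Theorem~\ref{T: limits}]
The orthonormal frame bundle of $(\mathcal X,g_0)$ is a smooth manifold (see \cite[Section~2.4]{MM}). Extend its structure group to the connected group $G=\mathrm{SO}(9)$ by the embedding $A\mapsto A\oplus\det A$. We obtain a closed smooth manifold $M$ with a locally free $G$-action and quotient $\mathcal X$. A connection gives a $G$-invariant metric $g$ on $M$ whose quotient metric is $g_0$.

We use the standard deformation of \cite{Cheeger,Yamaguchi}. Let $Q$ be a bi-invariant metric on $G$, and let $\hat g_\varepsilon$ be the metric on $M\cong(M\times G)/G$ induced by $g\oplus\varepsilon^2Q$. By O'Neill's formula,
\[
\sec(\hat g_\varepsilon)\geqslant\min\{0,\min\sec(g)\}.
\]
The metrics $\hat g_\varepsilon$ are $G$-invariant and have the same quotient metric as $g$, while the orbits have diameter $O(\varepsilon)$. Hence $(M,\hat g_\varepsilon)$ converges to $(\mathcal X,g_0)$.

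Multiply $g_0$, the metrics $\hat g_\varepsilon$ and the metrics $g_\varepsilon$ of Proposition~\ref{P: Ricci} by one sufficiently large constant. Then $\sec(\hat g_\varepsilon)\geqslant-1$ and $|\Ric(g_\varepsilon)|\leqslant 1$. The distance of the rescaled $g_0$, transported to $X$ by Theorem~\ref{T: orbifold}, is the required metric $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C: all dimensions}]
Let $X$ be Milnor's manifold. It is parallelizable away from a point and has signature $8$. So $p_1(X)=0$, and the signature theorem $45\sign(X)=(7p_2-p_1^2)[X]$ gives $p_2[X]=360/7$. Thus the second rational Pontryagin class of $X$, and that of $X\times\Sp^{n-8}$ for $n>8$, is not integral. By the topological invariance of rational Pontryagin classes \cite{Novikov}, none of these manifolds is homeomorphic to a smooth one. For $n=8$ the remaining claims are Theorems~\ref{T: orbifold} and~\ref{T: limits}. For $n>8$, multiply the orbifold and the approximating manifolds by a sufficiently large round sphere.
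\end{proof}

\begin{remark}\label{R: Milnor}
We recall why no closed smooth manifold $X'$ is homotopy equivalent to Milnor's manifold. The stable normal bundle of $X'$ would be fiber homotopy trivial over every $4$-sphere. Hence $q=\frac12p_1(X')$ would be divisible by $24$, and $q^2[X']$ by $32$. Then $\hat A(X')=(q^2[X']-8)/224$ would not be an integer, although $X'$ is spin.
\end{remark}

\end{document}
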